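# The exact dynamical arrest line of the spherical Blume–Emery–Griffiths $p$-spin model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine where the Langevin dynamics of the spherical Blume–Emery–Griffiths model with random $p$-body interactions, $p\ge3$, can be arrested, allowing for every initial condition. The answer is an explicit line $D_a(T)$ in the plane of temperature and crystal field. For $D<D_a$ there are $e^{N\Sigma+o(N)}$ arrested states with exponentially long lifetimes, and their complexity $\Sigma$ vanishes continuously on the line. For $D>D_a$ a typical sample has no arrested state, and the negative value of $\Sigma$ is the exponential rate of the probability that a sample has one. The line stays at finite $D$, so the arrest previously reported at arbitrarily large $D$ does not occur in typical samples. At low temperature the mixing time jumps across the line from exponential to $O(\log N)$.

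## I. Introduction

We study a mean-field glass whose density is free to fluctuate, and ask at which temperatures and chemical potentials its dynamics can be arrested at all. The system is the spherical version of the spin-1 Blume–Emery–Griffiths (BEG) model with random $p$-body interactions. Ferrari and Leuzzi [1] solved its statics with replicas. They found a dilute paramagnet, a dense paramagnet, and a glass with one step of replica symmetry breaking (1RSB).

Rainone, Ferrari, Paoluzzi and Leuzzi [2] then derived a mode-coupling equation for the equilibrium dynamics of the paramagnets. At large crystal field $D$ they found the dense paramagnet arrested as soon as it appears, along a line extending to $D=\infty$. The complexity of the trapping states is zero at one point of that line and negative beyond it. Their calculation presupposes that the system can be prepared in the dense paramagnet. It leaves open whether a given sample has such states, and what happens from other initial conditions.

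In the ordinary spherical $p$-spin model, metastable states are identified with solutions of the Thouless–Anderson–Palmer (TAP) equations [3]. Barrat, Burioni and Mézard [4] argued that the deepest ones survive up to a temperature $T_{\rm BBM}$ above the mode-coupling transition. Ben Arous and Jagannath [5] proved slow mixing below $T_{\rm BBM}$ for $p\ge4$ and asked whether this threshold is sharp. Fast mixing was proved at high temperature [6], and the dynamical equations were established for initial conditions near critical points or drawn from a Gibbs measure [7]. These works either treat special initial conditions or leave a gap between the slow and fast regimes.

For the BEG model we locate the limit of arrest from both sides, for all $p\ge3$ and $T>0$. The proof has two main steps. We first show that Biroli's dynamical TAP equations [8] hold simultaneously for all initial conditions. We then apply them to distributions of small Fisher information, which every trajectory reaches, an idea taken from the theory of sampling [9]. This forces every long-lived state to obey a mode-coupling equation, with no ansatz on its structure.

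## II. Model

Write $(x,y)=x\cdot y/N$, $\|x\|^2=(x,x)$ and $S=\{x\in\mathbb R^N:\|x\|=1\}$. A configuration is $X=(\sigma,\tau)\in S\times S$. Put $u=(\sigma+\tau)/2$ and $v=(\sigma-\tau)/2$. Then $(u,v)=0$, and the density is $d=\|u\|^2=1-\|v\|^2$. The Hamiltonian is

$$H=-V(u)+\mu Nd,\qquad V(u)=\frac1{\sqrt{2N^{p-1}}}\sum_{i_1,\dots,i_p}g_{i_1\dots i_p}u_{i_1}\cdots u_{i_p},\tag{1}$$

with $\mu=D-T\log2$ and independent standard Gaussians $g$. Thus $V$ has covariance $N\xi((u,u'))$, where $\xi(q)=q^p/2$. The sum includes repeated indices, as is usual in rigorous work. This makes $V$ isotropic and leaves the mean-field equations of Refs. [1,2] unchanged.

Let $\beta=1/T$ and $\pi\propto e^{-\beta H}$. The dynamics on $S\times S$ has generator $L=2(T\Delta-\nabla H\cdot\nabla)$, which is that of Ref. [2] with the clock running twice as fast. The letters $A$ and $a$ denote positive constants independent of $N$.

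For $E\ge E_\infty=\sqrt{2(p-1)/p}$, let $z_E$ be the smaller root of

$$pE=\frac1z+\frac{p(p-1)}2z,\tag{2}$$

and write $z_\infty=z_{E_\infty}=\sqrt{2/(p(p-1))}$. The function

$$\Theta(E)=\frac12-E^2-\frac12\log\frac{pz_E^2}2+\frac{p(p-1)}4z_E^2\tag{3}$$

is strictly decreasing and vanishes at the ground-state energy $E_0$. We use four known facts.

- **(F1)** At a fixed $y\in S$, the spherical Hessian of $V$ is $G-pV(y)/N$, where $G$ is a GOE matrix with spectral edge $pE_\infty$. The value $V(y)$, the spherical gradient and $G$ are independent. The mean number of critical points with $V\ge NE$ is $e^{N\Theta(E)+o(N)}$ [10].
- **(F2)** For $E_\infty<E<E_0$, that number divided by its mean tends to 1 in probability [11].
- **(F3)** For $E>E_0$, $\mathbb P(\max_SV\ge NE)=e^{N\Theta(E)+o(N)}$ [12].
- **(F4)** A spherical model whose mixture, with the temperature absorbed, satisfies $\zeta(r)\le-r-\log(1-r)$ on $[0,1)$ has quenched free energy $\zeta(1)/2$ [13].

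### A. The dynamical phase diagram

*a. The arrest line.* For $0\le q<d<1$ define

$$z(d,q)=\beta(d-q)q^{p/2-1},\qquad \Lambda(d,q)=\frac T{d-q}+\beta[\xi'(d)-\xi'(q)].$$

With $\max\emptyset=-\infty$, set

$$\mathcal D(T,E)=T\log2+\frac12\max\Big\{\Lambda(d,q)-\frac T{1-d}\ :\ z(d,q)=z_E,\ \ q\ge\frac{p-2}pd\Big\}.\tag{4}$$

On the branch $q\ge(p-2)d/p$, the function $z(d,\cdot)$ decreases from its maximum to 0. Moreover,

$$\partial_q\Lambda=\frac T{(d-q)^2}\Big(1-\frac{z^2}{z_\infty^2}\Big).\tag{5}$$

Raising $E$ lowers $z_E$, and so raises $q$ and $\Lambda$ at fixed $d$. Hence $\mathcal D$ is strictly increasing in $E$ where it is finite. It is also continuous with values in $[-\infty,\infty)$, and it tends to $+\infty$ with $E$. Define

$$D_a(T)=\mathcal D(T,E_0),\qquad E_*=\inf\{E\ge E_\infty:\mathcal D(T,E)\ge D\},\qquad\Sigma=\Theta(E_*).\tag{6}$$

Then $\Sigma$ is continuous in $D$ and has the sign of $D_a-D$.

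The line is finite exactly for $T<T_{\rm BBM}=2(1-2/p)^{p/2}/[(p-2)z_{E_0}]$. On the set in (4) one has $\Lambda\le Ad^{p/2-1}$, so $D_a$ is bounded above. As $T\to0$ the maximizing $d$ stays away from 0, and there $\Lambda=pE_0d^{p/2-1}+O(T)$. This gives

$$D_a(T)=\frac{pE_0}2-\sqrt{\frac{p(p-2)E_0T}2}+O(T).\tag{7}$$

*b. Arrested states.* For a probability measure $\nu=\psi^2\pi$, put $I(\nu)=\int|\nabla\psi|^2d\pi$. A sequence of measures is *slow* if $I(\nu)=o(N)$, that is, if its rate of entropy production is subextensive.

Let $M_t(X)$ be the thermal average of $u(t)$ started from $X$. An *arrested state* with magnetization $M$ is a slow sequence such that

$$\liminf_N\|M\|>0,\qquad\lim_{t\to\infty}\limsup_N\nu\big(\|M_t-M\|^2\big)=0.$$

It has *exponential lifetime* if, starting from $\nu$, at each time $t\le e^{aN}$ one has $(u(t),M)\ge a$ with probability at least $1-e^{-aN}$. A statement about sequences holds with a given probability if it holds along every sequence of samples taken from events of that probability.

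*c. Results.*

**Theorem 1.** *Fix $p\ge3$, $T>0$, $D\in\mathbb R$ and $\varepsilon>0$, and let $N$ be large.*

*(a) Let $D>D_a(T)$. With probability at least $1-e^{N(\Sigma+\varepsilon)}$ there is no arrested state, and for every initial condition $X$ the set $\{t\ge0:\|M_t(X)\|>\varepsilon\}$ has Lebesgue measure at most $A$. Conversely, an arrested state with exponential lifetime exists with probability at least $e^{N(\Sigma-\varepsilon)}$.*

*(b) Let $D<D_a(T)$. With probability tending to 1 there are at least $e^{N(\Sigma-\varepsilon)}$ arrested states with exponential lifetime, whose magnetizations are at mutual distance at least $a$. The spectral gap is at most $e^{-aN}$.*

*(c) Let $D\le D_a(T)$. With probability tending to 1, the magnetizations of all arrested states are covered by $e^{N(\Sigma+\varepsilon)}$ balls of radius $\varepsilon$.*

**Theorem 2.** *There is $T_0(p)>0$ such that, for $T<T_0$ and $D>D_a(T)$, with probability tending to 1 the spectral gap is at least $T/4$ and the worst-case total variation mixing time is $O(\log N)$.*

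## III. The dynamics

Let $K(g)=N^{-1/2}\sup_{|x_j|\le1}|g[x_1,\dots,x_p]|$. This norm is $N^{-1/2}$-Lipschitz in $g$ and has bounded mean. Hence $K\le K_0$ fails with probability at most $e^{-kN}$ for any prescribed $k$, provided $K_0$ is large. When $K\le K_0$, the quantities $V/N$, $\|\nabla V\|$ and $\nabla^2V$ (in operator norm) are bounded and Lipschitz on bounded sets of the norm $\|\cdot\|$.

Put $e=V(u)/N$ and $\lambda(X)=2\mu(1-d)+pe+2T$. Itô's formula gives

$$du=\big[\nabla V(u)-\lambda(X)u-(v,\nabla V(u))\,v\big]dt+\sqrt{2T}\,dW+dZ,\tag{8}$$

$$Ld=2\big[pe-\lambda(X)d+T\big]+O(1/N).\tag{9}$$

Here $W$ is a standard Brownian motion. The remainder $Z$ comes from the spherical constraints, and $\|Z\|^2$ has mean $O(1/N)$ on bounded time intervals.

We compare (8) with the process

$$dx=\big[\chi(\|x\|^2)\nabla V(x)-\lambda x\big]dt+\sqrt{2T}\,dW,\tag{10}$$

where $\lambda$ is constant and $\chi$ is a smooth cutoff, equal to 1 on $[0,2]$ and to 0 beyond 4. Let $\langle\cdot\rangle$ be the average over $W$, and let $U(t,s)=\partial x_t/\partial x_s$. Define $m_t=\langle x_t\rangle$ and

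$$C(t,s)=\langle(x_t,x_s)\rangle,\qquad Q(t,s)=(m_t,m_s),\qquad R(t,s)=\frac1N\big\langle\chi(\|x_s\|^2)\operatorname{Tr}U(t,s)\big\rangle.$$

**Lemma 1.** *Fix $K_0,\lambda_0,t_0,\varepsilon,k$. For large $N$, outside an event of probability $e^{-kN}$, the following holds whenever $K\le K_0$. For all $\|x_0\|\le1$, $|\lambda|\le\lambda_0$ and $s\le t\le t_0$, and for $w$ equal either to $x_s$ or to any fixed vector with $\|w\|\le1$,*

$$\big|\langle(w,\nabla V(x_t))\rangle-(\langle w\rangle,\nabla V(m_t))-O_w\big|\le\varepsilon,\tag{11}$$

*where*

$$\begin{aligned}O_w={}&\int_0^tR(t,r)\big[\xi''(C(t,r))\langle(w,x_r)\rangle-\xi''(Q(t,r))(\langle w\rangle,m_r)\big]dr\\&+\mathbf 1_{w=x_s}\int_0^sR(s,r)\big[\xi'(C(t,r))-\xi'(Q(t,r))\big]dr.\end{aligned}$$

The proof is in Appendix A. From now on we work on the event $\Omega_N$ that $K\le K_0$ and that (11) holds with $\varepsilon\to0$ and $t_0\to\infty$ sufficiently slowly. Its complement has probability at most $e^{-kN}$, with $k$ as large as we need. Given $X$, we run (10) with $x_0=u$ and $\lambda=\lambda(X)$.

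### A. Slow states and the fluctuation–dissipation relation

*a. Decomposition.* Consider the observables $d$ and $e$, together with $C$, $Q$, $R$ and $V(m_t)/N$ at rational times. Each is a bounded function of $X$ with squared gradient $O(1/N)$, by the estimates of Appendix A. Call a slow sequence *homogeneous* if all of them converge in $\nu$-probability to constants. Equicontinuity extends this convergence to all times.

Take the first $n$ observables and a smooth partition of unity $\sum_j\varphi_j^2=1$ of mesh $1/n$ on their range. The measures $\nu_j=\varphi_j^2\nu/\nu(\varphi_j^2)$ satisfy

$$\sum_j\nu(\varphi_j^2)\,I(\nu_j)=I(\nu)+O_n(1/N).$$

Let $n\to\infty$ slowly. Up to a vanishing weight, every slow sequence is then a mixture of slow components, and any selection of these components has a homogeneous subsequence.

*b. A reversible companion.* Let $\nu=\psi^2\pi$ be homogeneous, and let $d,e,\lambda$ now denote the limiting constants. By approximation we may take $\psi$ smooth and positive. The diffusion $\tilde X$ with generator $\tilde L=L+4T\nabla\log\psi\cdot\nabla$ is reversible for $\nu$. Its extra drift has mean square $16T^2I(\nu)=o(N)$.

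Stationarity and (9) give $\lambda d=pe+T$, and therefore $\lambda(1-d)=2\mu(1-d)+T$. These two relations exclude $d=0$ and $d=1$, so

$$\lambda=2\mu+\frac T{1-d}.\tag{12}$$

Under $\pi$ and given $u$, the vector $v$ is uniform on a sphere of radius at most $\sqrt N$ orthogonal to $u$. By the logarithmic Sobolev inequality on that sphere, its conditional relative entropy under $\nu$ is at most $AI(\nu)=o(N)$. Concentration of measure then gives $(v,\nabla V(u))\to0$ in $\nu$-probability. Hence

$$\nu\big(\|\tilde Lu-\nabla V(u)+\lambda u\|^2\big)\to0.\tag{13}$$

Start $X$, $\tilde X$ and $x$ from $\nu$ and drive them with the same noise. Gronwall's lemma, with (13) and the stationarity of $\tilde X$, shows that $\|u(t)-\tilde u(t)\|$ and $\|x_t-\tilde u(t)\|$ vanish in mean square on bounded time intervals. In particular, $M_t$, $m_t$ and $e^{t\tilde L}u$ agree asymptotically in $L^2(\nu)$, and the cutoff $\chi$ is inactive.

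*c. Correlation and response.* By the spectral theorem, the stationary correlation of $\tilde u$ is $c_N(t)=\int e^{-\omega t}n_N(d\omega)$ for a positive measure $n_N$. Its second moment $\nu(\|\tilde Lu\|^2)$ is bounded. Along a subsequence, $c_N\to c$ and $c_N'\to c'$ locally uniformly, and $c$ decreases from $d$ to a limit $q\ge0$. Reversibility and homogeneity give

$$C(t,s)=c(|t-s|),\qquad Q(t,s)=c(t+s).\tag{14}$$

Gaussian integration by parts in $W$ gives $\langle(x_t,\sqrt{2T}W_s)\rangle=2T\int_0^sR(t,r)\,dr+o(1)$ for $s\le t$. On the other hand, up to a negligible error, $\sqrt{2T}W_s$ is the martingale $\tilde u(s)-\tilde u(0)-\int_0^s\tilde Lu\,dr$. The mean overlap of this martingale with $\tilde u(t)$ is

$$c_N(t-s)-c_N(t)-\int_0^sc_N'(t-r)\,dr=2[c_N(t-s)-c_N(t)].$$

Comparing the two expressions, we obtain

$$R(t,s)=-\beta c'(t-s).\tag{15}$$

### B. Solving the equations in a slow state

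**Proposition 1.** *Every homogeneous slow sequence satisfies $0\le q<d<1$ and*

$$2\mu+\frac T{1-d}=\Lambda(d,q)\le\Lambda(d,q')\qquad\text{for all }q'\in[q,d).\tag{16}$$

*Suppose that $q>0$, and let $y=m_t/\|m_t\|$. As $N\to\infty$ and then $t\to\infty$, the spherical gradient of $V$ at $y$ vanishes in the norm $\|\cdot\|$, and $V(y)/N$ tends to a constant $E\ge E_*$, both in $\nu$-probability. This constant obeys (2) with $z=z(d,q)$.*

*Proof.* Equation (13) gives $c'(0)=pe-\lambda d=-T$, so $q<d$. By (14),

$$\|m_t-m_s\|^2\to c(2t)+c(2s)-2c(t+s),$$

which vanishes as $s,t\to\infty$. Hence $V(m_t)/N$ has a limit $h$, and $(m_s,\nabla V(m_t))\to ph$.

Again by (13), $c'(t)+\lambda c(t)$ is the limit of $\langle(x_s,\nabla V(x_{s+t}))\rangle$. Apply Lemma 1, insert (14) and (15), and let $s\to\infty$:

$$\begin{aligned}c'(t)+\lambda c(t)={}&ph-\beta(d-q)[q\xi''(q)+\xi'(q)]\\&-\beta\int_0^\infty c'(r)\big[\xi''(c(r))\,c(|r-t|)+\xi'(c(t+r))\big]dr.\end{aligned}$$

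Integrate the first term of the integrand by parts. Its contribution from $r>t$ cancels the second term, which leaves

$$c'(t)+[\lambda-\beta\xi'(d)]\,c(t)+\beta\int_0^t\xi'(c(t-r))\,c'(r)\,dr=\kappa,\tag{17}$$

with $\kappa=ph-\beta[d\xi'(q)+q(d-q)\xi''(q)]$.

At $t=0$ this gives $\lambda-\beta\xi'(d)=(T+\kappa)/d$. Letting $t\to\infty$ then gives $\kappa=Tq/(d-q)-\beta d\xi'(q)$. Together these yield

$$\lambda=\Lambda(d,q),\qquad ph=\frac{Tq}{d-q}+\beta q(d-q)\xi''(q).\tag{18}$$

For $q'\in(q,d)$ choose $t$ with $c(t)=q'$. Since $c'\le0$, the integral in (17) is at most $-\xi'(q')(d-q')$. Therefore $\kappa\le Tq'/(d-q')-\beta d\xi'(q')$, which is the same as $\lambda\le\Lambda(d,q')$. This step is a form of the maximum property of mode-coupling theory [14]. With (12), it proves (16).

Now let $q>0$ and $E=hq^{-p/2}$. The second equation in (18) is (2) with $z=z(d,q)$, so $E\ge E_\infty$ and $z(d,q)\ge z_E$. There is thus a $q'\ge\max\{q,(p-2)d/p\}$ with $z(d,q')=z_E$. For this $q'$, (16) gives $D\le\mathcal D(T,E)$, and hence $E\ge E_*$.

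It remains to control the gradient. By (13), $\langle\nabla V(x_t)\rangle-\lambda m_t$ agrees asymptotically with $\partial_te^{t\tilde L}u$, whose mean square norm is $c_N''(2t)\le t^{-2}$. Lemma 1 for fixed vectors $w$ writes $\langle\nabla V(x_t)\rangle-\nabla V(m_t)$ as an integral of $m_r$ against a kernel bounded by $A|c'(t-r)|$. This kernel is integrable, and $m_r-m_t$ vanishes at large times. So $\nabla V(m_t)$ becomes parallel to $m_t$. ∎

### C. $D>D_a$: no arrest

We prove the first assertion of Theorem 1(a). Choose $E\in(E_0,E_*)$ with $\Theta(E)<\Sigma+\varepsilon/2$. By (F1), with the required probability the sample lies in $\Omega_N$ and satisfies $\max_SV\le NE$.

Proposition 1 then forces $q=0$ in every homogeneous slow sequence. Since $\|\nu(u)\|^2\le c_N(2t)$ for all $t$, the barycenter $\nu(u)$ vanishes. By the decomposition, the same holds for every slow sequence. There is thus no arrested state, because its magnetization would equal $\nu(u)+o(1)$. Arguing by contradiction, we also obtain a $\delta>0$ such that, for large $N$,

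$$I(\nu)\le\delta N\quad\Longrightarrow\quad\|\nu(u)\|\le\varepsilon.\tag{19}$$

Let $\nu_t$ be the law at time $t$ from an arbitrary $X$. The curvature $\mathrm{Ric}+\beta\,\mathrm{Hess}\,H$ is at least $-A$. Wang's Harnack inequality [15] therefore gives

$$(e^Lf)^2(X)\le(e^Lf^2)(X')\,e^{A\,\mathrm{dist}(X,X')^2}.$$

The diameter is $O(\sqrt N)$, so integrating over $X'\sim\pi$ gives

$$\|d\nu_1/d\pi\|_{L^2(\pi)}\le e^{AN}.\tag{20}$$

The relative entropy of $\nu_1$ is thus at most $AN$, and it decreases at rate $8TI(\nu_t)$. The times with $I(\nu_t)>\delta N$ consequently have total measure at most $1+A/(8T\delta)$. At all other times (19) applies to $\nu_t(u)=M_t(X)$. ∎

### D. $D>D_a$ at low temperature: fast equilibration

We now prove Theorem 2, with $K_0$ depending only on $p$. By (7), $\mu\ge pE_0/4$ for small $T$. As in Sec. III C, every homogeneous slow sequence has $q=0$.

Taking $q'=d/2$ in (16) gives $\beta d\xi'(d)\le2^{p-1}T$. The equality in (16) gives $2\mu d\le T+\beta d\xi'(d)$. So $d=O(T)$, which in turn implies $\beta d\xi'(d)=O(T^{p-1})$. For small $T$ we conclude that $\mu d\le0.55\,T$.

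Let $\rho(X)$ be the smallest eigenvalue of $\mathrm{Ric}+\beta\,\mathrm{Hess}\,H$. On a tangent vector $(\delta\sigma,\delta\tau)$, with $\delta u,\delta v=(\delta\sigma\pm\delta\tau)/2$, this quadratic form equals

$$\begin{aligned}&\Big[1-\frac2N+\beta\Big(\frac{pe}2-\mu d\Big)\Big]\big(|\delta\sigma|^2+|\delta\tau|^2\big)\\&\quad+\beta\Big[2\mu|\delta u|^2-\nabla^2V[\delta u,\delta u]+2(v,\nabla V)\,\delta u\cdot\delta v\Big].\end{aligned}$$

Suppose $\mu d\le0.6\,T$. Then $\beta|e|=O(T^{1/2})$, $\|\nabla^2V\|_{\rm op}\le\mu$ and $\beta(v,\nabla V)^2=O(T)$. Completing the square bounds the second line below by $-O(T)|\delta v|^2$. Thus $\rho\ge1/4$ on this set for small $T$, while $\rho\ge-A$ everywhere.

Slow sequences concentrate on this set, so there is a $\delta>0$ such that $I(\nu)\le\delta N$ implies $\nu(\rho)\ge1/8$. For a small constant $\theta>0$ it follows that

$$2TI(\nu)+\theta N\nu(\rho)\ge\theta N/8\qquad\text{for all }\nu.$$

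This is a spectral positivity condition of the kind used in Ref. [16]. It says that $e^{t(L-\theta N\rho)}$ has $L^2(\pi)$ norm at most $e^{-\theta Nt/8}$. With (20) and the Feynman–Kac formula, for every initial condition,

$$\Big\langle e^{-\theta N\int_0^t\rho(X_s)ds}\Big\rangle\le e^{AN-\theta Nt/8}.$$

Jensen's inequality with exponent $2T/(\theta N)$ gives $\langle e^{-2T\int_0^t\rho}\rangle\le Ae^{-Tt/4}$.

We combine this with the standard gradient bounds [15]

$$|\nabla e^{tL}f|\le\big\langle e^{-2T\int_0^t\rho}\,|\nabla f|(X_t)\big\rangle,\qquad\|\nabla e^Lf\|_\infty\le A\|f\|_\infty.$$

The first, applied to an eigenfunction, shows that the gap is at least $T/4$. Both together give $\|\nu_t-\pi\|_{\rm TV}\le A\sqrt N\,e^{-Tt/4}$. ∎

## IV. Complexity and free energy

### A. Construction of the arrested states

Fix $E>E_*$, so that $D<\mathcal D(T,E)$ and $z_E<z_\infty$. We adapt the analysis of bands around critical points in Refs. [5,17] to a fluctuating density. Define

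$$\zeta(r)=\beta^2\big[\xi(q+(d-q)r)-\xi(q)-\xi'(q)(d-q)r\big],$$

$$\Phi(d,q)=\tfrac12\log[4(1-d)(d-q)]-\beta\mu d+\beta Eq^{p/2}+\tfrac12\zeta(1).$$

Differentiation gives

$$\partial_d\Phi=\frac\beta2\Big[\Lambda-\frac T{1-d}-2\mu\Big],\qquad\partial_q\Phi=\frac\beta2q^{p/2-1}\Big[pE-\frac1z-\frac{p(p-1)}2z\Big].$$

In the interior of the branch in (4), $q$ is a nondegenerate local maximum of $\Phi(d,\cdot)$. Along the branch, $\partial_d\Phi$ is analytic, is positive somewhere, and tends to $-\infty$ as $d\to1$. It therefore changes sign from positive to negative at an isolated zero. This gives a strict local maximum $(d_*,q_*)$ of $\Phi$, with $z(d_*,q_*)=z_E$ and $q_*>(p-2)d_*/p$.

Let $B_b$ be the disc of radius $b$ around this point. Fix $b$ so small that the point is the unique maximizer on the closure of $B_{2b}$. For $y\in S$, let $Z_y(B)$ be the partition function restricted to $(u,y)>0$ and $(d,(u,y)^2)\in B$.

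Condition on $y$ being critical with $V(y)=NE$. At fixed $d$ and $q=(u,y)^2$, the field $\beta V$ is then $\beta NEq^{p/2}$ plus a spherical model with mixture $\zeta$. Hence $\Phi$ is the annealed restricted free energy.

Near $(d_*,q_*)$ we have $z<z_\infty$ and $(d-q)/q<2/(p-2)$. For $j\ge2$, the coefficient of $r^j$ in $\zeta$ therefore satisfies

$$\frac{z^2}2\binom pj\Big(\frac{d-q}q\Big)^{j-2}\le\frac{2^{j-2}}{j!}\le\frac1j.$$

By (F4), $\Phi$ is also the quenched free energy there.

Fix $\eta<b$. Call a critical point $y$ *good* if its Hessian is at most $-a$ and

$$Z_y(B_{2b}\setminus B_\ell)\le e^{-a_\ell N}Z_y(B_\ell)\qquad\text{for }\ell=b\text{ and }\ell=\eta.\tag{21}$$

Markov's inequality bounds the left side of (21) by its annealed value. The quenched free energy and Gaussian concentration of $\log Z_y$ bound the right side from below. Concentration of the top eigenvalue in (F1) controls the Hessian. So, for suitable positive constants and small $\delta$, a critical point with $V(y)/N\in[E,E+\delta]$ fails to be good with conditional probability at most $e^{-a'N}$.

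Insert this bound in the Kac–Rice formula and apply the Cauchy–Schwarz inequality, using the determinant bound (B1). The mean number of points in this window that are not good is at most $e^{N[\Theta(E)-a'/2+o(1)]}$. Two conclusions follow.

- If $E<E_0$, then by (F1) and (F2) there are $e^{N\Theta(E)+o(N)}$ good points, with probability tending to 1.
- If $E>E_0$, then by (F3) a good point exists with probability $e^{N\Theta(E)+o(N)}$.

Both conclusions persist if $\eta$ and $\delta$ tend to 0 sufficiently slowly, as we now assume.

For good $y$, let $\varphi$ be a smooth cutoff in $(d,(u,y)^2)$, supported in $(u,y)>0$, equal to 1 on $B_b$ and to 0 outside $B_{2b}$. Put $\nu_y=\varphi^2\pi/\pi(\varphi^2)$. By (21), $I(\nu_y)\le e^{-aN}$ and $\nu_y$ concentrates at $(d_*,q_*)$. By reversibility,

$$\mathbb P_{\nu_y}\big(\varphi(X_t)=0\big)\le\frac{\mathbb E_\pi[\varphi(X_0)-\varphi(X_t)]^2}{\pi(\varphi^2)}\le4Tt\,I(\nu_y),$$

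which gives the exponential lifetime.

To identify the magnetization, take a homogeneous component of $\nu_y$. It has $d=d_*$ and $(m_t,y)\to\sqrt{q_*}$, so $q\ge q_*$. Both $q$ and $q_*$ solve the equality in (16). By (5), $\Lambda(d_*,\cdot)$ is strictly increasing on $[q_*,d_*)$, so $q=q_*$.

All components therefore solve the same Volterra equation (17), whose solution is unique by Gronwall's lemma. Consequently

$$\nu_y\big(\|M_t-\sqrt{q_*}\,y\|^2\big)\to c(2t)-q_*,$$

and the right side vanishes as $t\to\infty$. Thus $\nu_y$ is an arrested state with $M=\sqrt{q_*}\,y$.

Good points are at mutual distance at least $a$, because their Hessians are uniformly negative and the third derivatives of $V$ are bounded. Finally, suppose the spectral gap were much larger than $\max_yI(\nu_y)$. The Poincaré inequality would make every $\nu_y$ close to $\pi$ in total variation, which is impossible since their barycenters differ.

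Taking $E$ close to $E_*$ proves Theorem 1(b) and the converse in Theorem 1(a). ∎

### B. There are no further states

Let $\nu$ be an arrested state with magnetization $M$. Choose $t_j\to\infty$ with $\limsup_N\nu(\|m_{t_j}-M\|^2)\le8^{-j}$, and add the functions $\|m_{t_j}-M\|$ to the list of observables. By Markov's inequality, some homogeneous component satisfies $\|m_{t_j}-M\|\le2^{1-j}$ for all $j\ge2$.

Proposition 1 now shows that $M/\|M\|$ has vanishing spherical gradient and energy at least $E_*-o(1)$. The norm $\|M\|$ can be discretized with $O(1/\varepsilon)$ values. Theorem 1(c) thus follows from the next lemma, proved in Appendix B. ∎

**Lemma 2.** *For $E\in[E_\infty,E_0]$ and $\varepsilon>0$ there is $\delta>0$ with the following property. With probability tending to 1, the points of $S$ with $V\ge N(E-\delta)$ and spherical gradient of norm $\|\cdot\|$ at most $\delta$ are covered by $e^{N(\Theta(E)+\varepsilon)}$ balls of radius $\varepsilon$.*

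### C. Comparison with the earlier lines

For $\kappa=0$, Eq. (17) is the mode-coupling equation of Ref. [2], after normalizing $c$ and rescaling time. That equation is one member of a family, namely the member whose density solves the paramagnetic equation of state. Its plateau fixes an energy $E$ through (2). When $\Theta(E)<0$ this energy exceeds the ground-state value, and by Proposition 1 a typical sample contains no such state.

For $p=3$, where $E_0\approx1.1717$ and $z_0=z_{E_0}\approx0.4865$, Eq. (4) becomes

$$D_a(T)=T\log2+\max_q\Big[\frac32E_0\sqrt q+\frac{3Tz_0^2}{4q}-\frac T{2(1-q-Tz_0/\sqrt q)}\Big].$$

The maximum is over $q\ge(Tz_0/2)^{2/3}$ for which the last denominator is positive. This formula gives $D_a(0^+)\approx1.76$ and $D_a(0.2)\approx1.20$. The point $(T,D)=(0.2,2)$, reported as arrested in Ref. [2], lies well outside the arrested region.

The stationarity equations of $\Phi$ are the 1RSB equations of Ref. [1], with the breaking parameter traded for $E$. At low temperature $D_a$ is the turning point of their static branch, which they examined through the compressibility. Theorem 1 shows that this turning point is the limit of arrest for all initial conditions, and that it continues as such to temperatures where the glass is not the equilibrium state even at fixed density.

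## V. Conclusions

Arrest with zero complexity occurs along the whole boundary of the arrested region. At fixed $T<T_{\rm BBM}$, three regimes follow one another as $D$ increases.

1. For $D\le\mathcal D(T,E_\infty)$, arrested states exist at all energies in $(E_\infty,E_0)$, and $\Sigma=\frac12\log(p-1)-\frac{p-2}p$.
2. For $\mathcal D(T,E_\infty)<D<D_a$, the states with $E<E_*$ have melted, and $\Sigma$ decreases continuously to zero.
3. For $D>D_a$, no initial condition is arrested, except in a fraction $e^{N\Sigma+o(N)}$ of the samples.

Some questions remain. In the third regime we have proved loss of memory at every temperature, but full equilibration only below a temperature $T_0(p)$ that we have not computed. On the line itself we have only the upper bound of Theorem 1(c). We have also not determined which arrested states are reached from initial conditions chosen without knowledge of the couplings.

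## Appendix A: Derivation of the uniform dynamical TAP equations

We show that (11) fails with superexponentially small probability at each initial condition, and then take a union bound. The gain comes from the small overlap fluctuations of independent replicas, as in Subag's static argument [18]. We exploit it by integration by parts, in the manner of Stein's method for concentration [19]. Throughout, $K\le K_0+1$, which is a convex set of samples, and times are at most $t_0$.

### 1. Regularity

The drift in (10) has a Jacobian that is bounded and Lipschitz in operator norm. By Gronwall's lemma, $U$ is bounded and $\|x_t\|$ has bounded moments. Under a change of the parameters, $x_t$ (in the norm $\|\cdot\|$) and $U$ (in operator norm) change by at most

$$A\big(\|\delta x_0\|+|\delta\lambda|+|\delta g|/\sqrt N\big)\big(1+\sup_t\|W_t\|\big).$$

Let $Y$ be the expression inside the absolute value in (11). It is therefore $AN^{-1/2}$-Lipschitz in $g$, Lipschitz in $x_0$, $\lambda$ and fixed $w$, and Hölder continuous in the times.

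The path $x$ is also a Lipschitz function of $W$ in the Cameron–Martin norm. By the Gaussian Poincaré inequality, the following overlaps have variance $O(1/N)$: those between two times of one trajectory, those between two independent trajectories, and those with a fixed vector.

### 2. Integration by parts

Write $w\cdot\nabla V(x)=g\cdot\Gamma(w,x)$ with $\Gamma\in\mathbb R^{N^p}$. The covariance of $V$ gives

$$\Gamma(w,x)\cdot\Gamma(w',x')=N\big[\xi'((x,x'))(w,w')+\xi''((x,x'))(w,x')(x,w')\big].\tag{A1}$$

Define the vector field

$$F(g)=\langle\Gamma(w,x_t)\rangle-\Gamma(\langle w\rangle,m_t).$$

Expand $|F|^2$ using two independent trajectories and (A1). In each of the three terms the overlaps concentrate at the overlaps of the means. The leading orders cancel, so

$$|F|^2\le A\sqrt N.\tag{A2}$$

Next we compute the divergence of $F$ in $g$. For a multi-index $\alpha$ and the basis vectors $\mathbf e_j$,

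$$\frac{\partial x_{t,i}}{\partial g_\alpha}=\int_0^t\chi(\|x_r\|^2)\sum_jU_{ij}(t,r)\,\Gamma_\alpha(\mathbf e_j,x_r)\,dr.$$

Insert this in $\sum_\alpha\partial_{g_\alpha}\Gamma_\alpha(w,x_t)$ and use (A1). Differentiating the second argument of $\Gamma$ produces

$$\int_0^t\chi\,\xi''((x_t,x_r))\,(w,x_r)\operatorname{Tr}U(t,r)\,dr.$$

When $w=x_s$, differentiating the first argument produces

$$\int_0^s\chi\,\xi'((x_t,x_r))\operatorname{Tr}U(s,r)\,dr.$$

Every other term contains a matrix element such as $(x_r,Ux_t)$ in place of the trace, and has mean $O(1)$.

The same calculation applies to $\Gamma(\langle w\rangle,m_t)$, with $x_t$ and $w$ replaced by their means. Since $\operatorname{Tr}U/N$ is bounded and the overlaps concentrate, $\operatorname{div}F=NO_w+O(\sqrt N)$. Hence

$$g\cdot F-\operatorname{div}F=NY+O(\sqrt N).\tag{A3}$$

### 3. The tail bound

Take an $AN^{-1/2}$-Lipschitz function $\gamma(g)\in[0,1]$ that equals 1 on $\{K\le K_0,\ Y\ge\varepsilon/2\}$ and vanishes outside $\{K\le K_0+1,\ Y\ge\varepsilon/4\}$. Gaussian integration by parts, with (A2), (A3) and Hölder's inequality, gives

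$$\frac{\varepsilon N}8\,\mathbb E\gamma^N\le\mathbb E\big[\gamma^N(g\cdot F-\operatorname{div}F)\big]=N\,\mathbb E\big[\gamma^{N-1}F\cdot\nabla\gamma\big]\le AN^{3/4}\big(\mathbb E\gamma^N\big)^{1-1/N}.$$

Thus

$$\mathbb P(K\le K_0,\ Y\ge\varepsilon/2)\le\big(AN^{-1/4}\big)^N,$$

and the same bound holds for $-Y$. A net of $e^{AN}$ values of $(x_0,w,\lambda,s,t)$ approximates $Y$ everywhere to within $\varepsilon/2$. A union bound over this net proves Lemma 1. ∎

## Appendix B: Counting approximate critical points

Let $\mathcal H$ be the spherical Hessian of $V$, and let $\varrho$ be the semicircle law on $[-pE_\infty,pE_\infty]$. Define

$$\ell_\eta(E)=\frac12\int\log[(pE-x)^2+\eta^2]\,\varrho(dx).$$

As $\eta\to0$, $\ell_\eta$ converges locally uniformly to $\ell_0$. For $E\ge E_\infty$,

$$\Theta(E)=\tfrac12-E^2-\tfrac12\log(p/2)+\ell_0(E).$$

Lipschitz linear statistics of the GOE concentrate at speed $N^2$ [20]. This has two consequences. First, conditionally on $V(y)=NE$,

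$$(\mathbb E\det\mathcal H^2)^{1/2}\le e^{N\ell_0(E)+o(N)}.\tag{B1}$$

Second, by a net argument, with probability tending to 1 every $y\in S$ satisfies

$$\det(\mathcal H^2+\eta^2)^{1/2}\le e^{N[\ell_\eta(V(y)/N)+\eta]}.$$

To prove Lemma 2, choose $\eta\ll\varepsilon$, then $b\ll\eta^3$, then $\delta\ll b\eta$. At a point $y$ of the set to be covered, draw a Gaussian tangent vector $w$ with covariance $b^2(\mathcal H^2+\eta^2)^{-1}$. With high probability $\|w\|\le2b/\eta$ and $\|\mathcal Hw\|\le b(1+\eta)$, and the logarithm of the density at $w$ is within $o(N)$ of its mean.

Send these typical vectors to $S$ by the exponential map, which shrinks volume by a factor no smaller than $e^{-ANb^2/\eta^2}$. Their image has volume at least

$$(2\pi\mathrm e\,b^2)^{N/2}\,e^{-N[\ell_\eta(V(y)/N)+3\eta]}.\tag{B2}$$

By Taylor's formula, on this image the gradient has norm at most $b(1+2\eta)$, and $V/N$ is within $\eta$ of $V(y)/N$.

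Consider now an $\varepsilon$-separated family of such points with $V/N\in[E',E'+\eta]$. Their images are disjoint. They all lie in the set where the gradient has norm at most $b(1+2\eta)$ and $V/N\ge E'-\eta$. The gradient has variance $p/2$ per component and is independent of $V$, so this set has mean volume at most

$$(2\pi\mathrm e)^{N/2}\big[2\mathrm e\,b^2(1+2\eta)^2/p\big]^{N/2}e^{-N(E'-\eta)^2+o(N)}.$$

Apply Markov's inequality and divide by (B2). The size of the family is at most

$$\exp N\big[\tfrac12-E'^2-\tfrac12\log(p/2)+\ell_0(E')+o_\eta(1)\big].$$

Finitely many windows cover the energies above $E-\delta$, and $\Theta$ is decreasing. A maximal separated family is a covering, which proves the lemma. ∎
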